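\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cl}{\mathsf{cl}}
\newcommand{\sat}{\mathsf{sat}}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\cf}{\mathsf{cf}}
\newcommand{\Coll}{\mathsf{Coll}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\cccc}{\mathfrak{c}}

\begin{document}

\title{Productively Lindel\"of spaces of arbitrary tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A question of Michael asks whether the countable power of a productively Lindel\"of space must be Lindel\"of. Medini and Zdomskyy proved that, under the Continuum Hypothesis, this is so for spaces of countable tightness. We remove the restriction on the space: after a strongly compact cardinal is L\'evy-collapsed to $\omega_2$, every productively Lindel\"of space is Alster, hence powerfully Lindel\"of. The Continuum Hypothesis alone cannot give this, since together with $\square(\omega_2)$ it yields a counterexample of tightness $\omega_1$. There is also a counterexample whenever $0^\sharp$ does not exist. Thus Michael's question is independent of $\ZFC$, relative to a strongly compact cardinal, and an affirmative answer requires large cardinals. Under the Continuum Hypothesis alone, we weaken countable tightness to the absence of uncountable free sequences.
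\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the following problem of Michael (see \cite{alster} and \cite[Problem 1.2]{tallsurvey}). A space is called \emph{productively Lindel\"of} when its product with each Lindel\"of space is Lindel\"of, and \emph{powerfully Lindel\"of} when its countable power is Lindel\"of. The remaining definitions are collected in Section 2.

\begin{question}[Michael]\label{qmichael}
Must a productively Lindel\"of space be powerfully Lindel\"of?
\end{question}

The basic partial answer comes from \cite{alster}, where the class of spaces now named after Alster was isolated. Another proof of its second half is given in \cite[Section 3]{aurichizdomskyy}.

\begin{theorem}[Alster]\label{atheorem}
Every Alster space is productively Lindel\"of and powerfully Lindel\"of. Under $\CH$, every productively Lindel\"of space of weight at most $\omega_1$ is Alster.
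\end{theorem}

This suggests a stronger form of Question \ref{qmichael} (see \cite[Problem 1.5]{tallsurvey}).

\begin{question}\label{qalster}
Must a productively Lindel\"of space be Alster?
\end{question}

Still under $\CH$, Question \ref{qmichael} was answered affirmatively by Tall and Tsaban \cite{talltsaban} for sequential spaces, and by Burton and Tall \cite{burtontall} for spaces whose countable power has Lindel\"of number at most $\cccc$. The earlier result closest to ours is \cite[Theorem 4.3]{medinizdomskyy}.

\begin{theorem}[Medini, Zdomskyy]\label{mztheorem}
Under $\CH$, productively Lindel\"of spaces of countable tightness are powerfully Lindel\"of.
\end{theorem}

As far as we know, neither answer to either question has previously been shown to be consistent. Our main result is that, in the model of $\CH$ obtained by L\'evy-collapsing a strongly compact cardinal to $\omega_2$, Theorem \ref{mztheorem} holds with no assumption on the tightness and with the stronger conclusion ``Alster'' (see Theorem \ref{mainpositive} and Corollary \ref{allspaces}).

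The additional set theory cannot be avoided. From $\CH$ and $\square(\omega_2)$ we construct a productively Lindel\"of space of tightness $\omega_1$ that is not powerfully Lindel\"of (see Theorem \ref{mainnegative} and Corollary \ref{sharp}), and a counterexample of larger weight exists unless $0^\sharp$ does (see Corollary \ref{zerosharp}). So both questions are independent of $\ZFC+\CH$, relative to a strongly compact cardinal (see Corollary \ref{independent}). Before turning to these results, we show that $\CH$ by itself already allows a weaker hypothesis in Theorem \ref{mztheorem} (see Theorem \ref{mainfree}).

\section{Notation and terminology}

Our references are \cite{engelking} for topology and \cite{jech} for set theory. All spaces are Tychonoff. We write $w(X)$ and $t(X)$ for the weight and the tightness of $X$. An \emph{Alster cover} of $X$ is a family of $\mathsf{G}_\delta$ subsets of $X$ such that each compact subset of $X$ is contained in one of them. The space $X$ is \emph{Alster} if each such cover has a countable subcover. A metrizable Alster space is $\sigma$-compact, and a countable union of Alster subspaces is Alster. The class of productively Lindel\"of spaces contains the $\sigma$-compact spaces, and it is stable under closed subspaces, continuous images and countable unions.

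A sequence $(x_\alpha:\alpha<\omega_1)$ is \emph{free} if $\{x_\beta:\beta<\alpha\}$ and $\{x_\beta:\beta\geq\alpha\}$ have disjoint closures for each $\alpha$. A \emph{cluster point} of a transfinite sequence is a point in the closure of each of its tails. In a Lindel\"of space every $\omega_1$-sequence has a cluster point. Hence a Lindel\"of space of countable tightness has no free $\omega_1$-sequence.

Let $\II=[0,1]$. A \emph{box} in a cube $\II^\lambda$ is a product of non-empty relatively open intervals with rational endpoints, all but finitely many of them equal to $\II$. Boxes are $\sigma$-compact. For $S\subseteq\lambda$, denote by $\pi_S:\II^\lambda\longrightarrow\II^S$ the projection, and set $\sat_S(Z)=\pi_S^{-1}[\pi_S[Z]]$ for $Z\subseteq\II^\lambda$. This set decreases as $S$ increases. We say that $Z$ \emph{depends on} $S$ if $Z=\sat_S(Z)$. We will use three elementary facts.
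\begin{itemize}
\item[(F1)] If $Z$ is compact and $S$ is countable, then $\sat_S(Z)$ is a compact set with $\sigma$-compact complement.
\item[(F2)] If $Z$ is compact and $G\supseteq Z$ is a $\mathsf{G}_\delta$ set, then $\sat_S(Z)\subseteq G$ for some countable $S$.
\item[(F3)] If $Z$ is Lindel\"of and $z\notin Z$, then $z\notin\sat_S(Z)$ for some countable $S$.
\end{itemize}

Elementary submodels are taken in a large enough $H(\chi)$. ``Almost all'' means ``all but finitely many'', and $z=^*w$ means that $z,w\in2^\omega$ agree at almost all coordinates. Limit ordinals are non-zero.

Throughout, $\theta\geq\omega_2$ is a regular cardinal. For a set of ordinals $C$, let $\acc(C)=\{\beta\in C:\sup(C\cap\beta)=\beta>0\}$. A sequence $(C_\gamma:\gamma<\theta)$ is \emph{coherent} if $C_0=\varnothing$, $C_{\gamma+1}=\{\gamma\}$, $C_\gamma$ is club in $\gamma$ for limit $\gamma$, and $C_\beta=C_\gamma\cap\beta$ whenever $\beta\in\acc(C_\gamma)$. A \emph{thread} is a club $C\subseteq\theta$ such that $C_\beta=C\cap\beta$ for all $\beta\in\acc(C)$. The principle $\square(\theta)$ asserts that there is a coherent sequence with no thread. The principle $\square_\mu$ asserts that there is a coherent sequence of length $\mu^+$ whose terms have order type at most $\mu$. It implies $\square(\mu^+)$.

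\section{Free sequences}

We begin with the improvement of Theorem \ref{mztheorem} that needs only $\CH$. The proof combines the reflection strategy of \cite{medinizdomskyy} with Arhangel'skii's classical way of building free sequences.

\begin{theorem}\label{mainfree}
Assume $\CH$. A productively Lindel\"of space with no free $\omega_1$-sequence is powerfully Lindel\"of.
\end{theorem}
\begin{proof}
Let $X\subseteq\II^\lambda$ be such a space, and let $\UU$ be a cover of $X^\omega$ by boxes of $\II^{\omega\times\lambda}$. Take an elementary submodel $M$ of size $\omega_1$ with $[M]^{\leq\omega}\subseteq M$ and $X,\lambda,\UU\in M$. Set $N=M\cap\lambda$. Closures will be taken in $X$.

We claim that for each $x\in X$ there is a countable $D\subseteq X\cap M$ with $x\in\sat_N(\cl(D))$. Suppose that this fails for $x$. We choose points $x_\alpha\in X\cap M$ and increasing countable sets $S_\alpha\subseteq N$ for $\alpha<\omega_1$. At stage $\alpha$, apply (F3) in $\II^N$ to get $S_\alpha$ such that
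$$
x\notin\sat_{S_\alpha}(\cl(\{x_\beta:\beta<\alpha\})).
$$
Since $\pi_{S_\alpha}(x)\in M$, there is $x_\alpha\in X\cap M$ that agrees with $x$ on $S_\alpha$. In the end, every point of $\cl(\{x_\beta:\beta\geq\alpha\})$ agrees with $x$ on $S_\alpha$. So the sequence is free, a contradiction.

Now let $(x_n:n\in\omega)\in X^\omega$. The claim gives a single countable $D\subseteq X\cap M$ and points $y_n\in\cl(D)$ with $\pi_N(y_n)=\pi_N(x_n)$. Being regular and separable, $\cl(D)$ has weight at most $\cccc$, so $\cl(D)^\omega$ is Lindel\"of by Theorem \ref{atheorem}. As $D\in M$, some countable subfamily of $\UU$ that belongs to $M$ covers $\cl(D)^\omega$. Thus $(y_n:n\in\omega)\in U$ for some $U\in\UU\cap M$. This $U$ depends on $\omega\times N$, so it also contains $(x_n:n\in\omega)$.

We have shown that $\UU\cap M$ covers $X^\omega$. Its members depend on $\omega\times N$, and $\pi_N[X]^\omega$ is Lindel\"of by Theorem \ref{atheorem}. Hence it has a countable subcover.
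\end{proof}

The hypothesis of Theorem \ref{mainfree} puts no bound on the tightness, even for $\sigma$-compact spaces (see Okunev \cite{okunev}). For an example, add the constant function $1$ to the set of finitely supported elements of $2^\kappa$.

\section{Dropping the assumption on tightness}

Here we obtain a model in which Questions \ref{qmichael} and \ref{qalster} have affirmative answers. The ingredients are Theorem \ref{atheorem}, a Baire category argument, and an ultrafilter added by countably closed forcing. Such ultrafilters are a standard feature of the L\'evy collapse (see \cite{galvinjechmagidor} and \cite{cummings}), which Tall \cite{tallpoints} applied to spaces that remain Lindel\"of under countably closed forcing. We will not need any preservation hypothesis of that kind.

For a cardinal $\lambda\geq\omega_2$ and $A\subseteq[\lambda]^{\leq\omega_1}$, write $A^c=[\lambda]^{\leq\omega_1}\setminus A$. Let $\RR(\lambda)$ be the following statement. For every family $\AAA$ of at most $\lambda$ subsets of $[\lambda]^{\leq\omega_1}$ that is closed under complements, there are a countably closed poset $\PPP$ and families $\FF_p\subseteq\AAA$ for $p\in\PPP$ such that:
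\begin{itemize}
\item[(R1)] If $q\leq p$ then $\FF_p\subseteq\FF_q$.
\item[(R2)] If $A\in\AAA\setminus\FF_p$ then $A^c\in\FF_q$ for some $q\leq p$.
\item[(R3)] If $\FF\subseteq\FF_p$ and $S\subseteq\lambda$ are countable, then some $N\in[\lambda]^{\leq\omega_1}$ with $S\subseteq N$ belongs to every member of $\FF$.
\end{itemize}

\begin{lemma}\label{collapse}
Let $\kappa$ be inaccessible and let $G$ be $\Coll(\omega_1,{<}\kappa)$-generic over $V$, so that $\CH$ and $\kappa=\omega_2$ hold in $V[G]$.
\begin{enumerate}
\item If $\kappa$ is strongly compact in $V$, then $\RR(\lambda)$ holds in $V[G]$ for all $\lambda\geq\omega_2$.
\item If $\kappa$ is weakly compact in $V$, then $\RR(\omega_2)$ holds in $V[G]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $j:V\longrightarrow M$ be the ultrapower by a fine $\kappa$-complete ultrafilter on $[\lambda]^{<\kappa}$. Then $j$ has critical point $\kappa$, the model $M$ is closed under countable sequences, and there is $T\in M$ with $j[\lambda]\subseteq T\subseteq j(\lambda)$ and $|T|^M<j(\kappa)$. We have $j(\Coll(\omega_1,{<}\kappa))\cong\Coll(\omega_1,{<}\kappa)\times\PPP$, where $\PPP=\Coll(\omega_1,[\kappa,j(\kappa)))$ is countably closed in $V[G]$. If $H$ is $\PPP$-generic over $V[G]$, then $j$ lifts to $j:V[G]\longrightarrow M[G\times H]$, and $T\in j([\lambda]^{\leq\omega_1})$. In $V[G]$, set
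$$
\FF_p=\{A\in\AAA:p\Vdash T\in j(A)\}.
$$
Conditions (R1) and (R2) are clear. Given $\FF$ and $S$ as in (R3), take $H$ with $p\in H$. Then $T$ contains $j(S)=j[S]$ and belongs to every member of $j(\FF)=j[\FF]$. So $N$ exists by elementarity.

(2) In $V[G]$, each ordinal below $\kappa$ is an element of $[\kappa]^{\leq\omega_1}$. Code the sets $A\cap\kappa$ for $A\in\AAA$ by one subset of $\kappa$, and fix a name for it in $H(\kappa^+)^V$. In $V$, choose a transitive $M_0\prec H(\kappa^+)$ of size $\kappa$ that is closed under sequences of length less than $\kappa$ and has $V_\kappa$ and this name as elements. Weak compactness gives an elementary $j:M_0\longrightarrow M$ with critical point $\kappa$, where $M$ is transitive and has the same closure (see \cite{cummings}). With $\PPP$ and $H$ as above, lift it to $j:M_0[G]\longrightarrow M[G\times H]$, and set $\FF_p=\{A\in\AAA:p\Vdash\kappa\in j(A\cap\kappa)\}$. Since $M_0[G]$ is closed under countable sequences in $V[G]$, the previous verification goes through with $T=\kappa$.
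\end{proof}

\begin{theorem}\label{mainpositive}
Assume $\CH$ and $\RR(\lambda)$. Every productively Lindel\"of space of weight at most $\lambda$ is Alster.
\end{theorem}
\begin{proof}
Let $X\subseteq\II^\lambda$ be productively Lindel\"of, and suppose that $\GG$ is an Alster cover of $X$ with no countable subcover. For $N\subseteq\lambda$, call $Z\subseteq\II^\lambda$ \emph{$N$-small} if there is a countable $S\subseteq N$ such that countably many members of $\GG$ cover $X\cap\sat_S(Z)$. The $N$-small sets are closed under subsets and countable unions. By (F2), each $\sigma$-compact subset of $X$ is $S$-small for some countable $S$.

\smallskip
\noindent\emph{Claim 1. For each $N\in[\lambda]^{\leq\omega_1}$ there is a non-empty compact $K_N\subseteq\sat_N(X)$ such that, for every box $B$ meeting $K_N$, the set $K_N\cap B$ is not $N$-small.}

Suppose first that, for every compact $C\subseteq\pi_N[X]$, the set $\pi_N^{-1}[C]$ is $N$-small, with witness $S_C$. The projection of $\sat_{S_C}(\pi_N^{-1}[C])$ to $\II^N$ is a $\mathsf{G}_\delta$ set containing $C$, and $\pi_N[X]$ is Alster by Theorem \ref{atheorem}. So countably many of the sets $\sat_{S_C}(\pi_N^{-1}[C])$ cover $X$, which gives a countable subcover of $\GG$. Therefore some compact $K\subseteq\sat_N(X)$ is not $N$-small.

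Obtain $K_N$ from $K$ by removing all boxes $B$ such that $K\cap B$ is $N$-small. Then every $\sigma$-compact subset of $K\setminus K_N$ is $N$-small. Suppose that $B$ is a box and that $K_N\cap B$ is $N$-small, with witness $S$. For each compact $F\subseteq B$, the set $\sat_S(K_N\cap F)$ is $N$-small, and by (F1) the rest of $K\cap F$ is a $\sigma$-compact subset of $K\setminus K_N$. As $B$ is $\sigma$-compact, $K\cap B$ is $N$-small. It follows that $B$ misses $K_N$, and also that $B\neq\II^\lambda$. The latter shows that $K_N$ is not $N$-small, so it is non-empty. This proves Claim 1.

\smallskip
For each box $B$, let $A_B=\{N\in[\lambda]^{\leq\omega_1}:K_N\cap B\neq\varnothing\}$. Apply $\RR(\lambda)$ to these sets and their complements. For $p\in\PPP$, consider the compact set
$$
L_p=\II^\lambda\setminus\bigcup\{B:B\textrm{ is a box and }A_B^c\in\FF_p\}.
$$

\noindent\emph{Claim 2. If $A_B\in\FF_p$ then $L_p\cap B\nsubseteq X$.}

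Otherwise $L_p\cap B$ is a $\sigma$-compact subset of $X$, so it is $S$-small for some countable $S$. We may assume that $B$ depends on $S$. By (F1), the complement of $\sat_S(L_p)$ is covered by countably many boxes $B'$ with $A_{B'}^c\in\FF_p$. So (R3) gives $N\supseteq S$ such that $K_N$ meets $B$ and $K_N\subseteq\sat_S(L_p)$. But then
$$
K_N\cap B\subseteq\sat_S(L_p)\cap B=\sat_S(L_p\cap B)
$$
is $N$-small, against Claim 1. This proves Claim 2.

\smallskip
Let $M$ be a countable elementary submodel containing $X$, $\lambda$, $\PPP$ and the maps $p\mapsto\FF_p$ and $B\mapsto A_B$. Set $S=M\cap\lambda$, and note that every box depending on $S$ belongs to $M$. By Theorem \ref{atheorem}, the metrizable space $\pi_S[X]$ is $\sigma$-compact. So we can write $\sat_S(X)=\bigcup_{n\in\omega}H_n$, where each $H_n$ is compact and depends on $S$.

We construct decreasing conditions $p_n\in\PPP\cap M$ and boxes $B_n$ depending on $S$ such that
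$$
A_{B_n}\in\FF_{p_n}\quad\textrm{and}\quad\cl(B_{n+1})\subseteq B_n\setminus H_n.
$$
Start with $B_0=\II^\lambda$ and any $p_0\in\PPP\cap M$. Since $A_{B_0}^c=\varnothing$, we have $A_{B_0}\in\FF_{p_0}$ by (R2) and (R3). Given $p_n$ and $B_n$, Claim 2 and elementarity provide $z\in M$ with $z\in(L_{p_n}\cap B_n)\setminus X$. By (F3) and elementarity, $z\notin\sat_S(X)$. Hence there is a box $B_{n+1}$ depending on $S$ such that $z\in B_{n+1}$ and $\cl(B_{n+1})\subseteq B_n\setminus H_n$. Since $z\in L_{p_n}$, we have $A_{B_{n+1}}^c\notin\FF_{p_n}$. Now (R2) and elementarity give $p_{n+1}$.

Apply (R3) to a lower bound of the $p_n$. We get $N\supseteq S$ such that $K_N$ meets every $B_n$. By compactness, some point of $K_N$ lies in every $\cl(B_n)$, hence in no $H_n$. This contradicts $K_N\subseteq\sat_N(X)\subseteq\sat_S(X)$.
\end{proof}

\begin{corollary}\label{allspaces}
Let $\kappa$ be strongly compact. Then $\Coll(\omega_1,{<}\kappa)$ forces that $\CH$ holds and that every productively Lindel\"of space is Alster, hence powerfully Lindel\"of.
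\end{corollary}

\section{Two consequences of square}

This section prepares the combinatorics for the counterexample. We will use the following normalization, which is \cite[Lemma 3.2]{rinot}.

\begin{lemma}[Rinot]\label{rinot}
If $\square(\theta)$ holds, then there is a coherent sequence $(C_\gamma:\gamma<\theta)$ with no thread such that $\{\gamma<\theta:\min(C_\gamma)=\eta\}$ is stationary for every $\eta<\theta$.
\end{lemma}

The next lemma is a form of the indexed square obtained in \cite[Theorem 3.4]{lambiehansonlucke}. We include a version of that proof adapted to our notation.

\begin{lemma}[Lambie-Hanson, L\"ucke]\label{indexed}
Assume $\square(\theta)$. There are sets $D_k(\gamma)\subseteq\gamma$, for $k\in\omega$ and $\gamma<\theta$, with the following properties.
\begin{itemize}
\item[(D1)] The sets $D_k(\gamma)$ are closed in $\gamma$, increase with $k$, and have union $\gamma$.
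\item[(D2)] If $\beta\in D_k(\gamma)$ then $D_k(\beta)=D_k(\gamma)\cap\beta$.
\item[(D3)] Every member of $P_k=\{a\subseteq\theta:a\cap\xi=D_k(\xi)\textrm{ for all }\xi\in a\}$ is bounded in $\theta$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a sequence as in Lemma \ref{rinot}. For limit $\gamma$, let $i(\gamma)=\min(C_\gamma)$ if this ordinal is finite, and $i(\gamma)=0$ otherwise. Then $i(\beta)=i(\gamma)$ for $\beta\in\acc(C_\gamma)$. We secure (D1) and (D2) by recursion. For limit $\gamma$ we also require that $D_k(\gamma)=\varnothing$ when $k<i(\gamma)$, and that $\acc(C_\gamma)\subseteq D_{i(\gamma)}(\gamma)$.

Set $D_k(0)=\varnothing$ and $D_k(\gamma+1)=D_k(\gamma)\cup\{\gamma\}$. Let $\gamma$ be a limit. If $\acc(C_\gamma)$ is cofinal in $\gamma$, set $D_k(\gamma)=\bigcup\{D_k(\beta):\beta\in\acc(C_\gamma)\}$. For $k\geq i(\gamma)$ and $\beta<\beta'$ in $\acc(C_\gamma)$ we have $\beta\in D_k(\beta')$, so these sets end-extend one another, and the requirements are preserved.

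Otherwise $\cf(\gamma)=\omega$. Choose $\gamma_0<\gamma_1<\cdots$ cofinal in $\gamma$, with $\gamma_0=\max(\acc(C_\gamma))$ if $\acc(C_\gamma)\neq\varnothing$. Choose $i(\gamma)=k_0<k_1<\cdots$ with $\gamma_j\in D_{k_{j+1}}(\gamma_{j+1})$. The requirements are then met by setting $D_k(\gamma)=\varnothing$ for $k<k_0$, and $D_k(\gamma)=D_k(\gamma_j)\cup\{\gamma_j\}$ for $k_j\leq k<k_{j+1}$.

An unbounded $a\in P_k$ would be a club by (D1). It would then contain a limit $\gamma>\min(a)$ with $i(\gamma)>k$, which is impossible since $a\cap\gamma=D_k(\gamma)=\varnothing$.
\end{proof}

The second consequence attaches self-maps of $2^\omega$ to the steps of Todor\v{c}evi\'c's walks on ordinals \cite{todorcevic}. Fix distinct $=^*$-classes $R_j\subseteq2^\omega$ for $j\in\omega$, and let $Q_n=\bigcup_{j\geq n}R_j$. The sets $Q_n$ are countable, dense, closed under $=^*$ and decreasing, and $\bigcap_{n\in\omega}Q_n=\varnothing$. Call $h:2^\omega\longrightarrow2^\omega$ \emph{admissible} if it is continuous and $h[Q_m]\subseteq Q_m$ for every $m$.

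\begin{lemma}\label{admissible}
For every countable $Z\subseteq2^\omega$ and $n\in\omega$ there is an admissible $h$ with $h[Z]\subseteq Q_n$.
\end{lemma}
\begin{proof}
List $Z\cup Q_0$ without repetitions as $\{z_i:i\in\omega\}$, and choose $m_i\geq n$ with $z_i\notin Q_{m_i}$. We pick $h(z_i)\in Q_{m_i}$ recursively, keeping $h$ non-expansive for the usual ultrametric $\rho$. For $i>0$, let $z_j$ be a point nearest to $z_i$ among those with $j<i$. By density, we can pick $h(z_i)\in Q_{m_i}$ with $\rho(h(z_i),h(z_j))\leq\rho(z_i,z_j)$. Then, for every $l<i$,
$$
\rho(h(z_i),h(z_l))\leq\max\{\rho(z_i,z_j),\rho(z_j,z_l)\}\leq\rho(z_i,z_l).
$$
The continuous extension of $h$ to $2^\omega$ is as required.
\end{proof}

A \emph{system} on $\theta$ consists of a coherent sequence $(C_\gamma:\gamma<\theta)$ and admissible maps $(h_\gamma:\gamma<\theta)$ such that $h_\beta=h_\gamma$ whenever $\beta\in\acc(C_\gamma)$. Given a system and $\beta\in C_\gamma$, let $h_{\gamma\beta}$ be the identity if $\beta\in\acc(C_\gamma)$, and let $h_{\gamma\beta}=h_\gamma$ otherwise. Thus
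\begin{equation}\label{coherence}
h_{\gamma\xi}=h_{\beta\xi}\quad\textrm{whenever }\beta\in\acc(C_\gamma)\textrm{ and }\xi\in C_\beta.
\end{equation}
For $\alpha<\theta$, an \emph{$\alpha$-trajectory} is a point $y=(y_\gamma:\gamma<\theta)\in(2^\omega)^\theta$ such that, for every $\gamma>\alpha$,
$$
y_\gamma=^*h_{\gamma\beta}(y_\beta),\quad\textrm{where }\beta=\min(C_\gamma\setminus\alpha).
$$
Here $\alpha\leq\beta<\gamma$. By induction, if $y_\alpha\in Q_n$ then $y_\gamma\in Q_n$ for all $\gamma\geq\alpha$.

The system is \emph{rich} if, whenever $n\in\omega$, $B\subseteq\theta$ is unbounded, and $y^\alpha$ is an $\alpha$-trajectory for each $\alpha\in B$, there are unboundedly many limit $\gamma<\theta$ such that
\begin{equation}\label{capture}
\{\alpha\in B\cap\gamma:y^\alpha_\gamma\in Q_n\}\textrm{ is cofinal in }\gamma.
\end{equation}

\begin{lemma}\label{uncountable}
In a rich system, given $n$, $B$ and $(y^\alpha:\alpha\in B)$ as above, \eqref{capture} holds for some $\gamma$ of cofinality $\omega_1$.
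\end{lemma}
\begin{proof}
Fix a limit $\beta<\theta$. We show by induction on $\gamma\geq\beta$ that, for all sufficiently large $\alpha<\beta$, every $\alpha$-trajectory $y$ with $y_\beta\in Q_n$ has $y_\gamma\in Q_n$. Let $\gamma>\beta$. If $\beta\in\acc(C_\gamma)$, then $\min(C_\gamma\setminus\alpha)=\min(C_\beta\setminus\alpha)$ for all $\alpha<\beta$, so $y_\gamma=^*y_\beta$ by \eqref{coherence}. Otherwise $C_\gamma\cap\beta$ is bounded in $\beta$. Let $\gamma'=\min(C_\gamma\setminus\beta)$. For all large $\alpha<\beta$ we then have $y_\gamma=^*h_{\gamma\gamma'}(y_{\gamma'})$, and the inductive hypothesis applies to $\gamma'$.

Consequently, the supremum of a strictly increasing $\omega_1$-sequence of limit ordinals satisfying \eqref{capture} also satisfies \eqref{capture}.
\end{proof}

\begin{lemma}\label{rich}
There is a rich system on $\theta$ in each of the following cases.
\begin{enumerate}
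\item $\CH$ and $\square(\theta)$ hold.
\item $\theta=\mu^+=2^\mu$, where $\mu\geq\cccc$, $\cf(\mu)>\omega$ and $\square_\mu$ holds.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases $\cccc<\theta$. So, when checking richness, we may shrink $B$ and assume that $y^\alpha_\alpha$ has the same value $z$ for all $\alpha\in B$.

(1) Write $2^\omega=\{z_\xi:\xi<\omega_1\}$ and $Z_\eta=\{z_\xi:\xi<\eta\}$. For $\eta=\delta+m<\omega_1$, where $\delta$ is zero or a limit and $m\in\omega$, use Lemma \ref{admissible} to choose an admissible $g_\eta$ with $g_\eta[Z_\eta]\subseteq Q_m$. Take $(C_\gamma:\gamma<\theta)$ from Lemma \ref{rinot}. Set $h_\gamma=g_{\min(C_\gamma)}$ if $\gamma>0$ and $\min(C_\gamma)<\omega_1$, and let $h_\gamma$ be the identity otherwise. This is a system.

Let $n$, $B$, $(y^\alpha:\alpha\in B)$ and $z$ be given. Choose a limit $\delta<\omega_1$ such that $Z_\delta$ contains $Q_0\cup\{z\}$ and is closed under $=^*$ and under $g_\eta$ for all $\eta<\delta$. For $\eta\geq\delta$ we have $g_\eta[Z_\delta]\subseteq Q_0\subseteq Z_\delta$. So $Z_\delta$ is closed under all the maps of the system. By induction, $y^\alpha_\beta\in Z_\delta$ whenever $\alpha\in B$ and $\beta\geq\alpha$.

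Let $S$ be the stationary set of limit $\gamma$ with $\min(C_\gamma)=\delta+n$. Suppose that $\gamma\in S$ and $\alpha\in(B\cap\gamma)\setminus\acc(C_\gamma)$. Then $\beta=\min(C_\gamma\setminus\alpha)$ is not in $\acc(C_\gamma)$, so
$$
y^\alpha_\gamma=^*g_{\delta+n}(y^\alpha_\beta)\in Q_n.
$$
It remains to see that $(B\cap\gamma)\setminus\acc(C_\gamma)$ is cofinal in $\gamma$ for unboundedly many $\gamma\in S$. If not, Fodor's lemma gives $\varepsilon<\theta$ such that $(B\cap\gamma)\setminus\varepsilon\subseteq\acc(C_\gamma)$ for unboundedly many $\gamma$. By coherence, $\alpha\in\acc(C_{\alpha'})$ for all $\alpha<\alpha'$ in $B\setminus\varepsilon$. Then $\bigcup\{C_\alpha:\alpha\in B\setminus\varepsilon\}$ is a thread, a contradiction.

(2) Start with a $\square_\mu$-sequence. For some ordinal $\tau$, the set $S$ of those $\gamma$ of cofinality $\omega$ for which $C_\gamma$ has order type $\tau$ is stationary. Delete the first $\tau+1$ elements of each $C_\gamma$ whose order type exceeds $\tau$. The resulting sequence is coherent, and $\acc(C_\gamma)\cap S=\varnothing$ for all $\gamma$.

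Shelah \cite{shelah} proved that $2^\mu=\mu^+$ implies $\diamondsuit(S')$ for every stationary $S'\subseteq\{\gamma<\mu^+:\cf(\gamma)\neq\cf(\mu)\}$. So $\diamondsuit(S)$ holds. Since there are at most $\cccc$ admissible maps, we obtain sets $B_\gamma\subseteq\gamma$ and admissible maps $h_\gamma$, for $\gamma\in S$, with the following property: for every $B\subseteq\theta$ and every admissible $h$, stationarily many $\gamma\in S$ satisfy $B_\gamma=B\cap\gamma$ and $h_\gamma=h$. For $\gamma\in S$, replace $C_\gamma$ by a cofinal subset of $\gamma$ of order type $\omega$, chosen inside $B_\gamma$ if $B_\gamma$ is cofinal in $\gamma$. For $\gamma\notin S$, let $h_\gamma$ be the identity. This is a system.

Given $n$, $B$, $(y^\alpha:\alpha\in B)$ and $z$, choose an admissible $h$ with $h(z)\in Q_n$. Stationarily many $\gamma\in S$ have $C_\gamma\subseteq B$ and $h_\gamma=h$. For each of them, $y^\alpha_\gamma=^*h(z)$ for all $\alpha\in C_\gamma$, so \eqref{capture} holds.
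\end{proof}

\section{A counterexample}

We now construct productively Lindel\"of subspaces $A_n$ of a compact space $K$ whose product is not Lindel\"of (see Theorem \ref{mainnegative}). The space $K$ is built over $\prod_{k\in\omega}P_k$ in the spirit of Fedorchuk's resolutions. The key step is Lemma \ref{key}, which restricts the Lindel\"of subspaces of $K\setminus A_n$. Indexed squares were used in \cite{lambiehansonlucke} for an analogous purpose, namely to obtain a $\theta$-Knaster poset whose countable power is not $\theta$-c.c.

For the whole section, fix sets $D_k(\gamma)$ and $P_k$ as in Lemma \ref{indexed}, and a rich system on $\theta$. No relation between the two is assumed. View $P_k$ as a subspace of $2^\theta$. It is closed, and it contains every $D_k(\gamma)$ by (D2). Set $P=\prod_{k\in\omega}P_k$. For $b=(b_k:k\in\omega)\in P$, $\gamma<\theta$ and $k\in\omega$, define
$$
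\Delta^\gamma_k(b)=\sup\{\xi+1:\xi\in b_k\cap D_k(\gamma)\}\leq\gamma.
$$
By (D2), $b_k\cap D_k(\gamma)$ is an initial segment of $D_k(\gamma)$. So $\Delta^\gamma_k(b)>\eta$ holds exactly when $D_k(\gamma)\setminus\eta$ is non-empty and its least element belongs to $b_k$. This is a clopen condition on $b$. Hence $\Delta^\gamma_k$ is a continuous map into the ordinal space $\gamma+1$.

Let $K$ be the set of all $(b,y)\in P\times(2^\omega)^\theta$ such that, whenever $\Delta^\gamma_k(b)<\gamma$,
\begin{equation}\label{rule}
y_\gamma(k)=h_{\gamma\beta}(y_\beta)(k),\quad\textrm{where }\beta=\min(C_\gamma\setminus\Delta^\gamma_k(b)).
\end{equation}
Given $b$, one can therefore build $y$ with $(b,y)\in K$ by recursion on $\gamma$. The bit $y_\gamma(k)$ is dictated by an earlier coordinate if $\Delta^\gamma_k(b)<\gamma$, and it may be chosen freely if $\Delta^\gamma_k(b)=\gamma$.

\begin{lemma}\label{compact}
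The space $K$ is compact.
\end{lemma}
\begin{proof}
Let $(b,y)\in\cl(K)$. Fix $\gamma$ and $k$ with $\Delta^\gamma_k(b)<\gamma$, and let $\beta=\min(C_\gamma\setminus\Delta^\gamma_k(b))$. By continuity of $h_{\gamma\beta}$, it is enough to show that $y'_\gamma(k)=h_{\gamma\beta}(y'_\beta)(k)$ for all $(b',y')\in K$ with $b'$ close enough to $b$.

If $\beta\notin\acc(C_\gamma)$, then the ordinals $\eta$ with $\min(C_\gamma\setminus\eta)=\beta$ form an open interval, namely $[0,\beta]$ or $(\max(C_\gamma\cap\beta),\beta]$. So the desired equation is an instance of \eqref{rule} for $b'$ close to $b$.

Suppose that $\beta\in\acc(C_\gamma)$. Then $h_{\gamma\beta}$ is the identity and $\Delta^\gamma_k(b)=\beta$. As $\beta$ is a limit, $D_k(\gamma)\cap\beta$ is cofinal in $\beta$. Hence $\beta\in D_k(\gamma)$ by (D1), and $D_k(\beta)=D_k(\gamma)\cap\beta$ by (D2). The condition $\Delta^\gamma_k(b')\leq\beta$ defines a neighborhood of $b$. Let $(b',y')\in K$ satisfy it, and set $\eta=\Delta^\gamma_k(b')$. If $\eta=\beta$, then $y'_\gamma(k)=y'_\beta(k)$ by \eqref{rule}. If $\eta<\beta$, then $\Delta^\beta_k(b')=\eta$ as well. Setting $\xi=\min(C_\gamma\setminus\eta)=\min(C_\beta\setminus\eta)$, we get
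$$
y'_\gamma(k)=h_{\gamma\xi}(y'_\xi)(k)=h_{\beta\xi}(y'_\xi)(k)=y'_\beta(k)
$$
from \eqref{rule} and \eqref{coherence}.
\end{proof}

Let $E=\{\alpha<\theta:\cf(\alpha)>\omega\}$. By (D1), if $\alpha\in E$ then $D_k(\alpha)$ is cofinal in $\alpha$ for almost all $k$. Say that $(b,y)\in K$ has \emph{level} $\alpha\in E$ if $b_k=D_k(\alpha)$ for almost all $k$. By (D1), a point has at most one level.

\begin{lemma}\label{level}
If $(b,y)\in K$ has level $\alpha$, then $y$ is an $\alpha$-trajectory.
\end{lemma}
\begin{proof}
Let $\gamma>\alpha$. For almost all $k$, the set $b_k=D_k(\alpha)=D_k(\gamma)\cap\alpha$ is cofinal in $\alpha$, so that $\Delta^\gamma_k(b)=\alpha$. Now apply \eqref{rule}.
\end{proof}

For $n\in\omega$, $\alpha\in E$ and $\delta<\theta$, define
\begin{align*}
A_n^\alpha&=\{(b,y)\in K:(b,y)\textrm{ has level }\alpha\textrm{ and }y_\alpha\in Q_n\},\\
\Sigma_\delta&=\{(b,y)\in K:D_k(\delta)\subseteq b_k\textrm{ for almost all }k\}.
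\end{align*}
Set $A_n=\bigcup\{A_n^\alpha:\alpha\in E\}$ and $A_n^{\leq\delta}=\bigcup\{A_n^\alpha:\alpha\in E,\ \alpha\leq\delta\}$. The set $\Sigma_\delta$ is $\sigma$-compact, and it contains all points of level at least $\delta$. Therefore
\begin{equation}\label{split}
A_n\subseteq A_n^{\leq\delta}\cup\Sigma_\delta.
\end{equation}
Furthermore, $A_n^\alpha$ is the union of the countably many compact sets
$$
K(\alpha,m,q)=\{(b,y)\in K:y_\alpha=q\textrm{ and }b_k=D_k(\alpha)\textrm{ for all }k\geq m\},
$$
where $m\in\omega$ and $q\in Q_n$.

\begin{lemma}\label{limits}
Let $\gamma\in E$, and let $(\alpha_i:i<\cf(\gamma))$ be increasing and cofinal in $\gamma$. For each $i$, suppose that $x^i=(b^i,y^i)\in\Sigma_{\alpha_i}$ and that $b^i_k\subseteq\gamma$ for almost all $k$.
\begin{enumerate}
\item There is a cofinal subsequence of $(x^i:i<\cf(\gamma))$ all of whose cluster points have level $\gamma$.
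\item If $y^i_\gamma\in Q_n$ for all $i$, then there are $m\in\omega$, $q\in Q_n$ and a cofinal subsequence all of whose cluster points lie in $K(\gamma,m,q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\cf(\gamma)>\omega$, after passing to a cofinal subsequence we have a single $m$ such that $\alpha_i\in D_k(\gamma)$ and $D_k(\alpha_i)\subseteq b^i_k\subseteq\gamma$ for all $i$ and all $k\geq m$. Let $(b,y)$ be a cluster point and let $k\geq m$. From $D_k(\alpha_i)=D_k(\gamma)\cap\alpha_i$ we get $D_k(\gamma)\subseteq b_k\subseteq\gamma$. In particular $\alpha_i\in b_k$, so $b_k\cap\alpha_i=D_k(\alpha_i)$ for all $i$. Hence $b_k=D_k(\gamma)$. For the second part, also make $y^i_\gamma$ constant, which is possible because $Q_n$ is countable.
\end{proof}

\begin{lemma}\label{bounded}
The space $A_n^{\leq\gamma}$ is Alster for all $n\in\omega$ and $\gamma<\theta$.
\end{lemma}
\begin{proof}
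We use induction on $\gamma$. If $\gamma\notin E$, then $A_n^{\leq\gamma}$ is empty or a countable union of earlier such spaces. So let $\gamma\in E$, and let $\GG$ be an Alster cover of $A_n^{\leq\gamma}$. For $m\in\omega$ and $q\in Q_n$, choose a $\mathsf{G}_\delta$ subset $G_{m,q}$ of $K$ that contains $K(\gamma,m,q)$ and whose trace on $A_n^{\leq\gamma}$ belongs to $\GG$. By the inductive hypothesis, it suffices to show that these sets cover $A_n^{\leq\gamma}\setminus A_n^{\leq\beta}$ for some $\beta<\gamma$.

If they do not, there are points $x^i=(b^i,y^i)\in A_n^{\alpha_i}$ lying in no $G_{m,q}$, where $(\alpha_i:i<\cf(\gamma))$ is increasing and cofinal in $\gamma$. By Lemma \ref{level}, $y^i_\gamma\in Q_n$ for all $i$. Take $m$, $q$ and a subsequence as in Lemma \ref{limits}(2). Since $K$ is compact, every open set containing $K(\gamma,m,q)$ contains a tail of this subsequence. Since $\cf(\gamma)>\omega$, so does $G_{m,q}$. This is a contradiction.
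\end{proof}

\begin{lemma}\label{key}
If a Lindel\"of subspace $L$ of $K$ meets $\Sigma_\delta$ for every $\delta<\theta$, then it meets $A_n$ for every $n\in\omega$.
\end{lemma}
\begin{proof}
Let $B$ be the set of levels of points of $L$. We first check that $B$ is unbounded. Starting from any $\delta_0<\theta$, use (D3) to choose strictly increasing ordinals $\delta_i<\theta$ and points $(b^i,y^i)\in L\cap\Sigma_{\delta_i}$, for $i<\omega_1$, such that $\bigcup_{k\in\omega}b^i_k\subseteq\delta_{i+1}$. Let $\alpha=\sup_{i<\omega_1}\delta_i$. The subsequence given by Lemma \ref{limits}(1) has a cluster point in $L$, because $L$ is Lindel\"of. So $\alpha\in B$.

For each $\alpha\in B$, choose $(b^\alpha,y^\alpha)\in L$ of level $\alpha$. Fix $n$. By Lemmas \ref{level} and \ref{uncountable}, there are $\gamma<\theta$ of cofinality $\omega_1$ and an increasing sequence $(\alpha_i:i<\omega_1)$ in $B$, cofinal in $\gamma$, such that $y^{\alpha_i}_\gamma\in Q_n$ for all $i$. The subsequence given by Lemma \ref{limits}(2) again has a cluster point in $L$, and this point belongs to $A_n^\gamma$.
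\end{proof}

\begin{lemma}\label{productive}
Each $A_n$ is productively Lindel\"of.
\end{lemma}
\begin{proof}
Let $Y$ be Lindel\"of, and let $\UU$ be a family of open subsets of $K\times Y$ that covers $A_n\times Y$. The set $(K\times Y)\setminus\bigcup\UU$ is closed in the Lindel\"of space $K\times Y$. So its projection $L$ to $K$ is Lindel\"of, and $L\cap A_n=\varnothing$. By Lemma \ref{key}, $L$ misses some $\Sigma_\delta$. This means that $\UU$ covers $(A_n^{\leq\delta}\cup\Sigma_\delta)\times Y$. The latter space is Lindel\"of, because $A_n^{\leq\delta}$ is Alster by Lemma \ref{bounded} and $\Sigma_\delta$ is $\sigma$-compact. By \eqref{split}, countably many members of $\UU$ cover $A_n\times Y$.
\end{proof}

\begin{lemma}\label{product}
The space $\prod_{n\in\omega}A_n$ is not Lindel\"of.
\end{lemma}
\begin{proof}
For $\alpha\in E$, let $O_\alpha$ consist of all $((b^n,y^n):n\in\omega)\in\prod_{n\in\omega}A_n$ such that
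$$
(b^n,y^n\!\upharpoonright\!\alpha)\neq(b^0,y^0\!\upharpoonright\!\alpha)\textrm{ for some }n.
$$
These sets are open and increase with $\alpha$. Since levels are unique and $\bigcap_{n\in\omega}Q_n=\varnothing$, we have $\bigcap_{n\in\omega}A_n=\varnothing$. So the product contains no constant sequence, and the sets $O_\alpha$ cover it. Every countable subset of $E$ is bounded in $E$, so it remains to show that no single $O_\alpha$ is the whole product.

Fix $\alpha\in E$ and let $b=(D_k(\alpha):k\in\omega)$. Build $(y_\gamma:\gamma<\alpha)$ by recursion, obeying \eqref{rule}. As $\Delta^\alpha_k(b)=\alpha$ for almost all $k$, only finitely many bits of $y_\alpha$ are dictated. So for each $n$ we can choose $y_\alpha\in Q_n$, and then continue the recursion to obtain a point $(b,y^n)\in A_n^\alpha$. The sequence of these points is not in $O_\alpha$.
\end{proof}

\begin{lemma}\label{tightness}
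If $\theta=\omega_2$ then $t(K)\leq\omega_1$.
\end{lemma}
\begin{proof}
First we show that $t(P)\leq\omega_1$. Let $Y\subseteq P$ and $b\in\cl(Y)$. Take an elementary submodel $M$ of size $\omega_1$ with $\omega_1\cup\{P,Y,b\}\subseteq M$, and let $\delta=M\cap\omega_2$. Every basic neighborhood of $b$ that mentions only ordinals below $\delta$ meets $Y\cap M$. By (D3), every point of $P\cap M$ is a sequence of subsets of $\delta$. Hence $b\in\cl(Y\cap M)$.

Let $\pi:K\longrightarrow P$ be the projection. Given $b\in P$, choose $\sigma<\omega_2$ containing every $b_k$ as a subset. Then $\Delta^\gamma_k(b)<\gamma$ for all $k$ and all $\gamma>\sigma$. So the compact fiber $\pi^{-1}(b)$ projects injectively into $(2^\omega)^{\sigma+1}$, and it has weight at most $\omega_1$.

Now let $Y\subseteq K$ contain the closure of each of its subsets of size at most $\omega_1$. It is enough to show that $Y$ is closed. Let $x\in\cl(Y)$, and let $U$ be a clopen neighborhood of $x$. By compactness, $\pi[Y\cap U]$ also contains the closure of each of its subsets of size at most $\omega_1$. So it is closed, and it contains $\pi(x)$. As $U$ was arbitrary, $x$ is in the closure of $Y\cap\pi^{-1}(\pi(x))$. The bound on the weight of the fiber now gives $x\in Y$.
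\end{proof}

\begin{theorem}\label{mainnegative}
Assume either hypothesis of Lemma \ref{rich}. Then there is a zero-dimensional productively Lindel\"of space $X$ with $w(X)\leq\theta$ that is not powerfully Lindel\"of, and hence not Alster. If $\theta=\omega_2$, then in addition $t(X)\leq\omega_1$.
\end{theorem}
\begin{proof}
Both hypotheses imply $\square(\theta)$, so Lemmas \ref{indexed} and \ref{rich} supply the objects fixed at the start of this section. Let $X=\bigoplus_{n\in\omega}A_n$. It is productively Lindel\"of by Lemma \ref{productive}. Its countable power contains $\prod_{n\in\omega}A_n$ as a closed subspace, so it is not Lindel\"of by Lemma \ref{product}. The remaining assertions follow from $X\subseteq K\times\omega$ and Lemma \ref{tightness}.
\end{proof}

\section{Independence and large cardinals}

We conclude by putting the two halves together. The first corollary shows that, under $\CH$ alone, neither the bound on the weight in Theorem \ref{atheorem} nor the bound on the tightness in Theorem \ref{mztheorem} can be raised to the next cardinal.

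\begin{corollary}\label{sharp}
Assume $\CH$ and $\square(\omega_2)$. There is a productively Lindel\"of space $X$ with $w(X)=\omega_2$ and $t(X)=\omega_1$ that is not powerfully Lindel\"of.
\end{corollary}
\begin{proof}
Apply Theorem \ref{mainnegative} with $\theta=\omega_2$. Smaller values of $w(X)$ and $t(X)$ are excluded by Theorems \ref{atheorem} and \ref{mztheorem}.
\end{proof}

\begin{corollary}\label{independent}
If the existence of a strongly compact cardinal is consistent, then Questions \ref{qmichael} and \ref{qalster} are independent of $\ZFC+\CH$.
\end{corollary}
\begin{proof}
Both answers are affirmative in the model of Corollary \ref{allspaces}. Both are negative in $\mathsf{L}$ by Corollary \ref{sharp}, since $\CH$ and $\square_{\omega_1}$ hold there (see \cite{jensen}).
\end{proof}

\begin{corollary}\label{zerosharp}
If Question \ref{qmichael} has an affirmative answer, then $0^\sharp$ exists.
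\end{corollary}
\begin{proof}
If $0^\sharp$ does not exist, then Jensen's covering theorem implies that $\square_\mu$ and $2^\mu=\mu^+$ hold at every singular strong limit cardinal $\mu$ (see \cite{jech}). Apply Theorem \ref{mainnegative} with $\mu=\beth_{\omega_1}$.
\end{proof}

We have not determined the exact consistency strength of an affirmative answer for all spaces. For spaces of weight at most $\omega_2$, in the presence of $\CH$, the bounds do match.

\begin{corollary}
The following are equiconsistent over $\ZFC$.
\begin{itemize}
\item There is a weakly compact cardinal.
\item $\CH$ holds, and all productively Lindel\"of spaces of weight at most $\omega_2$ are powerfully Lindel\"of.
\end{itemize}
\end{corollary}
\begin{proof}
One direction follows from Lemma \ref{collapse}(2) and Theorem \ref{mainpositive}. Conversely, the second statement refutes $\square(\omega_2)$ by Corollary \ref{sharp}. By results of Jensen and Todor\v{c}evi\'c, the failure of $\square(\omega_2)$ implies that $\omega_2$ is weakly compact in $\mathsf{L}$ (see \cite[(1.10)]{todorcevic}).
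\end{proof}

\begin{thebibliography}{99}

\bibitem{alster} K. Alster. On the class of all spaces of weight not greater than $\omega_1$ whose Cartesian product with every Lindel\"of space is Lindel\"of. \emph{Fund. Math.} 129 (1988), 133--140.

\bibitem{aurichizdomskyy} L. F. Aurichi, L. Zdomskyy. Internal characterizations of productively Lindel\"of spaces. arXiv:1704.03843.

\bibitem{burtontall} P. Burton, F. D. Tall. Productive Lindel\"ofness and a class of spaces considered by Z. Frol\'ik. \emph{Topology Appl.} 159 (2012), 3097--3102.

\bibitem{cummings} J. Cummings. Iterated forcing and elementary embeddings. In \emph{Handbook of Set Theory}, Springer, 2010.

\bibitem{engelking} R. Engelking. \emph{General Topology}. Heldermann Verlag, 1989.

\bibitem{galvinjechmagidor} F. Galvin, T. Jech, M. Magidor. An ideal game. \emph{J. Symbolic Logic} 43 (1978), 284--292.

\bibitem{jech} T. Jech. \emph{Set Theory}. Third millennium edition, Springer, 2003.

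\bibitem{jensen} R. B. Jensen. The fine structure of the constructible hierarchy. \emph{Ann. Math. Logic} 4 (1972), 229--308.

\bibitem{lambiehansonlucke} C. Lambie-Hanson, P. L\"ucke. Squares, ascent paths, and chain conditions. \emph{J. Symbolic Logic} 83 (2018). arXiv:1709.04537.

\bibitem{medinizdomskyy} A. Medini, L. Zdomskyy. Productively Lindel\"of spaces of countable tightness. arXiv:1405.6107.

\bibitem{okunev} O. Okunev. A $\sigma$-compact space without uncountable free sequences can have arbitrary tightness. \emph{Questions Answers Gen. Topology} 23 (2005).

\bibitem{rinot} A. Rinot. Chain conditions of products, and weakly compact cardinals. \emph{Bull. Symbolic Logic} 20 (2014), 293--314.

\bibitem{shelah} S. Shelah. Diamonds. \emph{Proc. Amer. Math. Soc.} 138 (2010), 2151--2161.

\bibitem{tallpoints} F. D. Tall. On the cardinality of Lindel\"of spaces with points $G_\delta$. \emph{Topology Appl.} 63 (1995), 21--38.

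\bibitem{tallsurvey} F. D. Tall. Set-theoretic problems concerning Lindel\"of spaces. arXiv:1104.2796.

\bibitem{talltsaban} F. D. Tall, B. Tsaban. On productively Lindel\"of spaces. \emph{Topology Appl.} 158 (2011). arXiv:1104.1759.

\bibitem{todorcevic} S. Todor\v{c}evi\'c. Partitioning pairs of countable ordinals. \emph{Acta Math.} 159 (1987), 261--294.

\end{thebibliography}

\end{document}
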